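\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\B}{\mathbb{B}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\RR}{\mathrm{R}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Fo}{\mathcal{F}}
\newcommand{\Sch}{\mathcal{S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alb}{Alb}

\title{The Lefschetz and K\"unneth standard conjectures:\\ the case of ball quotients}
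\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We begin with the conjectures. Let $X$ be a smooth projective complex variety of pure dimension $n$, let $\HH^*(X)$ be its Betti cohomology with rational coefficients, and let $L$ be an ample class. Write $\PP^i(X)$ for the primitive cohomology. By the hard Lefschetz theorem, there is a unique operator $\Lambda$ such that $\Lambda x=0$ and $\Lambda L^jx=L^{j-1}x$ for $x\in\PP^i(X)$ and $1\le j\le n-i$.

\begin{conjecture}[Grothendieck, cf.\ \cite{Kl}]\label{conj}
For every $i\le n$, the inverse of $L^{n-i}:\HH^i(X)\to\HH^{2n-i}(X)$ is induced by an algebraic cycle on $X\times X$. Equivalently, $\Lambda$ is algebraic.
\end{conjecture}

We call the assertion for a given $i$ the Lefschetz standard conjecture in degree $i$. The full conjecture implies that the K\"unneth projectors $p^r_X$ onto the $\HH^r(X)$ are algebraic, and that homological and numerical equivalence agree on $X$. It holds for abelian varieties \cite{Lie}. For a general variety, the only degrees below $n$ in which it is known are $0$ and $1$.

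For Shimura varieties, Morel and Suh \cite{MS} deduced from Arthur's conjectures that the sum of the even K\"unneth projectors is a Hecke operator. As they point out, Hecke operators commute with $L$, so they cannot give the individual projectors, let alone $\Lambda$. In this paper we get past that obstruction for quotients of the complex ball, by using the Albanese varieties of their congruence covers.

Let $F\ne\Q$ be a totally real field with ring of ad\`eles $\A$, and let $E$ be a CM quadratic extension of $F$. Let $V$ be a Hermitian space over $E$ of dimension $n+1\ge3$, of signature $(n,1)$ at one real place $v_0$ and definite at the others. Put $\G=\U(V)$ and let $\B$ be the $n$-ball. For a neat open compact subgroup $K$ of $\G(\Af)$, the Shimura variety
\[S^K=\G(F)\backslash(\B\times\G(\Af)/K)\]
is smooth and projective of dimension $n$. We take for $L$ the canonical class.

We write $h(X)$ for the Chow motive of $X$ with rational coefficients. We say that a Chow motive is \emph{CM of weight $i$} if it is a direct factor of a finite sum of motives $h^i(A)$, where the $A$ are abelian varieties with complex multiplication. Such a motive is finite-dimensional in the sense of Kimura. Our main result is the following.

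\begin{theorem}\label{thA}
Let $k=\lfloor n/2\rfloor$. There is a decomposition of Chow motives
\[h(S^K)=h^0\oplus\dots\oplus h^k\oplus h'\oplus h^{2n-k}\oplus\dots\oplus h^{2n}\]
such that:
\begin{itemize}
\item[(i)] the realization of each $h^r$ is $\HH^r(S^K)$;
\item[(ii)] for $i\le k$, the morphism $L^{n-i}:h^i\to h^{2n-i}(n-i)$ is an isomorphism;
\item[(iii)] for $i\le k$, the motive $h^i$ is CM of weight $i$.
\end{itemize}
In particular, $S^K$ satisfies the Lefschetz standard conjecture in every degree $i\le n/2$, and its K\"unneth projectors $p^r$ are algebraic for $r\le n/2$ and for $r\ge 3n/2$.
\end{theorem}

\begin{corollary}\label{cor}
\begin{itemize}
\item[(i)] Every smooth complete intersection of ample divisors in $S^K$ of dimension at most $n/2+1$ satisfies all the standard conjectures.
\item[(ii)] Let $Y$ be a product of CM abelian varieties and of varieties $S^K$ of dimension at least $2i$, possibly attached to different data. Then the generalized Hodge conjecture holds for $Y$ in degrees $i$ and $2\dim Y-i$.
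\end{itemize}
\end{corollary}

Part (ii) uses the recent proof of the Hodge conjecture for CM abelian varieties \cite{OAI}. Nothing else in the paper depends on it.

We also have a version in all degrees, for which we assume a consequence of Arthur's conjectures, called condition (A) and spelled out in section \ref{theta}. It attaches a parameter $\psi=\boxplus_j\,\mu_j\boxtimes[k_j]$ to each representation $\pi_f$ of $\G(\Af)$ that occurs in the cohomology. We call $\psi$ \emph{elementary} if the integers $k_j>1$ are all equal and the corresponding $\mu_j$ are characters. This is the case whenever Arthur's $\mathrm{SL}_2$ acts with at most one nontrivial Jordan block.

\begin{theorem}\label{thB}
Assume condition (A). There is a Hecke operator $e$, acting as a projector on $\HH^*(S^K)$, such that:
\begin{itemize}
\item[(i)] $e$ is the identity on the $\pi_f$-isotypic part, for every $\pi_f$ with elementary parameter;
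\item[(ii)] the operators $\Lambda e$ and $p^re$, $0\le r\le 2n$, are algebraic;
\item[(iii)] for $r\ne n$, the space $e\HH^r(S^K)$ is the realization of a direct factor of $h(S^K)$ that is CM of weight $r$.
\end{itemize}
\end{theorem}

Both theorems come from a statement about cup products. Let $\HH^*(S)=\varinjlim_K\HH^*(S^K)$. For $i\geq1$, let $\RR^i\subset\HH^i(S)$ be the span of the products of $i$ elements of $\HH^1(S)$, and put $\RR^0=\HH^0(S)$.

\begin{theorem}\label{thC}
Let $i<n$, and let $\mathrm{Q}^i=\HH^i(S)/(\RR^i+L\HH^{i-2}(S))$.
\begin{itemize}
\item[(i)] If $i\le n/2$, then $\mathrm{Q}^i=0$.
\item[(ii)] Under condition (A), no $\pi_f$ with elementary parameter occurs in $\mathrm{Q}^i\otimes\C$.
\end{itemize}
\end{theorem}

Here is what we owe to earlier work.
\begin{itemize}
\item[(i)] The essential automorphic input is the theorem of Bergeron, Millson and Moeglin \cite{BMM} that classes of low degree are theta lifts (Theorem \ref{th-BMM} below). It rests on the endoscopic classification \cite{Mok}, whose last missing ingredients are supplied by \cite{AGIKMS} and \cite{HD}. The factorization of the archimedean cocycles into cocycles of degree one is also in \cite{BMM}, and Theorem \ref{thC}(i) is a global form of it.
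\item[(ii)] Products of one-forms on ball quotients were studied by Clozel \cite{Cl}, and in degree two by Stover and Toledo \cite{ST}. On Picard modular surfaces they are the source of the cycles on CM abelian varieties found in \cite{OAI}; see also \cite{Mi}. We use them in the other direction, to carry cycles from abelian varieties to Shimura varieties.
\item[(iii)] The motivic argument of section \ref{reduction} is a variant of the arguments of Kleiman \cite{Kl}, lifted to Chow motives by Kimura's nilpotence theorem.
\end{itemize}

\begin{remark}
For a single ball quotient, a statement containing Corollary \ref{cor}(ii) appears in \cite{BMM}. In the arXiv version it is derived from the assertion that $\HH^{a,b}\oplus\HH^{b,a}$ is defined over $\Q$ in low degree. That assertion fails in the tower as soon as an Albanese variety has a simple factor of dimension greater than one.

Indeed, such a factor has a primitive CM type. So it has holomorphic eigenforms $\omega_1,\omega_2$ such that some $\alpha\in\mathrm{Aut}(\C)$, acting on the coefficients, makes exactly one of them antiholomorphic. By real approximation, $\omega_1\wedge g^*\omega_2\neq0$ for some $g\in\G(F)$. This class has type $(2,0)$, and its image under $\alpha$ has type $(1,1)$. We therefore use only the automorphic theorem of \cite{BMM}, and we make no assumption on the signatures of the spaces that it produces.
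\end{remark}

We do not prove the whole of Conjecture \ref{conj} for $S^K$. The final section describes what is missing, and shows that special subvarieties cannot supply it.

\section{Reduction to Theorem \ref{thC}}\label{reduction}

We recall the facts that we need on abelian motives, prove a splitting criterion, and then deduce the results of the introduction from Theorem \ref{thC}.

\subsection{Review of abelian motives}

Our motives are contravariant. Thus $L$ is a morphism $h(X)\to h(X)(1)$, and $h(X)^\vee=h(X)(n)$.

The motive of an abelian variety has a canonical decomposition $h(A)=\bigoplus_i h^i(A)$, compatible with products \cite{DM}. The motive $\mathbf{1}(-1)$ is $h^2$ of any elliptic curve. Hence, if $M$ and $N$ are CM of weights $i$ and $j$, then $M\otimes N$ is CM of weight $i+j$ and $M(-1)$ is CM of weight $i+2$.

Let $\mathcal{A}b$ be the full pseudo-abelian rigid tensor subcategory of Chow motives generated by complex abelian varieties. Its image in the category of homological motives is abelian and semisimple, by theorems of Lieberman \cite{Lie} and Jannsen \cite{Ja}. Homologically trivial endomorphisms of its objects are nilpotent, by Kimura \cite{Ki}, so that projectors and isomorphisms lift. Therefore, for every morphism $f:M\to M'$ in $\mathcal{A}b$:
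\begin{itemize}
\item[(a)] there is a direct factor of $M$ whose realization is a complement of $\ker\HH^*(f)$;
\item[(b)] if $\HH^*(f)$ is bijective, then $f$ is an isomorphism.
\end{itemize}

Finally, the Albanese variety of every connected component of $S^K$ has complex multiplication. See section 4 of \cite{Liu}, and \cite{MR} for the earlier case of Picard modular surfaces.

\subsection{A splitting criterion}

\begin{proposition}\label{split}
Let $X$ be a smooth projective complex variety of pure dimension $n$, with ample class $L$. Let $e$ be an endomorphism of $h(X)$ that acts on cohomology as a projector commuting with $L$, and let $k<n$. Suppose that for each $i\le k$ there is a morphism $u_i:M_i\to h(X)$, with $M_i$ CM of weight $i$, such that
\[e\HH^i(X)\subset u_i\HH^*(M_i)+L\HH^{i-2}(X).\]
Then there are motives $N_i$, CM of weight $i$, and morphisms $v_i:N_i\to h(X)$ inducing isomorphisms $\HH^*(N_i)\simeq e\PP^i(X)$. Moreover the morphism
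\[v=\sum L^jv_i:\quad N=\bigoplus_{i\le k}\ \bigoplus_{0\le j\le n-i}N_i(-j)\longrightarrow h(X)\]
has a left inverse $w$, such that $vw$ acts on cohomology as the orthogonal projector, for the Poincar\'e pairing, onto $T_k=\bigoplus_{i\le k}\bigoplus_jL^je\PP^i(X)$.
\end{proposition}

\begin{proof}
Each $e\PP^i(X)$ is a Hodge substructure of $\PP^i(X)$. By the Hodge--Riemann relations, the form $\int_XL^{n-i}xy$ is nondegenerate on it. The Lefschetz strings issued from different $\PP^i(X)$ are orthogonal, so the Poincar\'e pairing is nondegenerate on $T_k$.

We argue by induction on $k$, starting from the empty case $k=-1$. Let $p$ be the projector $vw$ obtained for $k-1$. We have $e\HH^k(X)=e\PP^k(X)\oplus Le\HH^{k-2}(X)$. The first summand is orthogonal to $T_{k-1}$ and the second is contained in it. So the hypothesis shows that the realization of
\[u=(1-p)\,e\,u_k:M_k\to h(X)\]
has image exactly $e\PP^k(X)$.

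The morphism $u^\vee L^{n-k}u:M_k\to M_k^\vee(-k)$ lies in $\mathcal{A}b$. Its realization is the bilinear form $\int_XL^{n-k}u(x)u(y)$, whose kernel is $\ker\HH^*(u)$. By (a), there is a direct factor $N_k$ of $M_k$ such that $v_k=u|_{N_k}$ induces an isomorphism $\HH^*(N_k)\simeq e\PP^k(X)$.

Now $v$ induces an isomorphism $\HH^*(N)\simeq T_k$. Let $v^\dagger:h(X)=h(X)^\vee(-n)\to N^\vee(-n)$ be its transpose. The realization of $v^\dagger v$ is the Poincar\'e pairing on $T_k$, so $v^\dagger v$ is invertible by (b). We take $w=(v^\dagger v)^{-1}v^\dagger$.
\end{proof}

\subsection{Proof of Theorems \ref{thA} and \ref{thB} modulo Theorem \ref{thC}}

The space $(\RR^i)^K$ is finite-dimensional. So there is a level $K'\subset K$ at which all its elements are sums of products of classes of degree one. Choose an Albanese map for each connected component $Y$ of $S^{K'}$. Pulling back along these maps and pushing forward to $S^K$, we get a morphism
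\[u_i:\ M_i=\bigoplus_Yh^i(\Alb Y)\longrightarrow h(S^{K'})\longrightarrow h(S^K).\]
The motive $M_i$ is CM of weight $i$, and the image of $\HH^*(u_i)$ contains $(\RR^i)^K$.

\begin{proof}[Proof of Theorem \ref{thA}]
Taking $K$-invariants is exact. So by Theorem \ref{thC}(i), Proposition \ref{split} applies with $e=1$ and $k=\lfloor n/2\rfloor$. For $r\le k$ or $r\ge2n-k$, let $h^r$ be the image under $v$ of $\bigoplus_{i+2j=r}N_i(-j)$. Let $h'$ be the sum of the kernel of $w$ and of the images of the remaining summands of $N$.

Assertion (i) is the Lefschetz decomposition, and (iii) is clear. For $r\le k$ and $i+2j=r$, the morphism $L^{n-r}$ carries the summand embedded by $L^jv_i$ identically onto the summand embedded by $L^{j+n-r}v_i$. This gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
The Hecke algebra $\mathcal{H}_K$ with rational coefficients acts on $\HH^*(S^K)$ by algebraic correspondences that commute with $L$. The action is semisimple, because the Hodge metric is $\G(\Af)$-invariant. Hence some $e\in\mathcal{H}_K$ acts as the projector onto the isotypic components of those simple modules that occur in no $(\mathrm{Q}^i)^K$ with $i<n$. Assertion (i) follows from Theorem \ref{thC}(ii).

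By construction, Proposition \ref{split} applies to $e$ with $k=n-1$, and $e\HH^*(S^K)$ is the orthogonal sum of $T_{n-1}$ and $e\PP^n(S^K)$. This gives (iii).

Let $q^r$ be the projection of $N$ onto $\bigoplus_{i+2j=r}N_i(-j)$. For $r\ne n$ we have $p^re=vq^rwe$ on cohomology, and $p^ne=e-\sum_{r\neq n}p^re$. Let $\lambda:N\to N(-1)$ kill the summands of index $(i,0)$ and send the summand of index $(i,j)$ identically to the summand of index $(i,j-1)$ of $N(-1)$. Then $\Lambda e=v\lambda we$. This gives (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Let $Y$ be the complete intersection. For $i<\dim Y$ we have $i\le n/2$, and $h^i\to h(Y)$ is surjective on $\HH^i$ by the weak Lefschetz theorem. Proposition \ref{split}, with $e=1$ and $k=\dim Y-1$, shows as above that $\Lambda$ is algebraic on $Y$. Over $\C$ this implies the other standard conjectures \cite{Kl}.

(ii) By Theorem \ref{thA} and the K\"unneth formula, there is an algebraic correspondence inducing a surjection $\HH^i(A)\to\HH^i(Y)$, where $A$ is a disjoint union of CM abelian varieties. Let $U\subset\HH^i(Y)$ be a Hodge substructure of Hodge coniveau at least $c$. It lifts to a Hodge substructure of $\HH^i(A)$, by semisimplicity. The generalized Hodge conjecture holds for CM abelian varieties \cite{OAI}, so the lift is supported in codimension $c$. Correspondences preserve the coniveau filtration \cite{AK}, so $U$ is supported in codimension $c$. The case of degree $2\dim Y-i$ follows by hard Lefschetz, since multiplication by $L$ raises both the Hodge coniveau and the codimension of support by one.
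\end{proof}

\section{The theta correspondence}\label{theta}

\subsection{Cohomological representations}

Let $K_\infty$ be the product of $\U(n)\times\U(1)\subset\G(F_{v_0})$ and of the compact groups $\G(F_v)$ at the other real places. The holomorphic tangent space of $\B$ is $\pp^+=\C^n$, on which $\U(n)$ acts by the standard representation and $t\in\U(1)$ acts by $t^{-1}$. The antiholomorphic tangent space $\pp^-$ is its dual. Differential forms of type $(a,b)$ on the tower $(S^K)_K$ are the elements of
\[\Hom_{K_\infty}\bigl(\wedge^a\pp^+\otimes\wedge^b\pp^-,\ C^\infty(\G(F)\backslash\G(\A))\bigr).\]

For $a+b\le n$, let $\sigma_{a,b}\subset\wedge^a\pp^+\otimes\wedge^b\pp^-$ be the kernel of the contraction. It is irreducible, with $\U(n)$-highest weight
\[\nu_{a,b}=(1^a,0^{n-a-b},(-1)^b),\]
where the exponents denote repetitions. By Matsushima's formula and \cite[VI.4]{BW}, there is an irreducible unitary representation $A(a,b)$ of $\G(F\otimes\mathbb{R})$, containing $\sigma_{a,b}$ once, such that the $A(a,b)$-isotypic part of the space of automorphic forms is $A(a,b)\otimes\PP^{a,b}(S)$.

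We say that an irreducible space $\pi$ of automorphic forms has \emph{type $(a,b)$} if $\pi_\infty\simeq A(a,b)$. The irreducible $\G(\Af)$-subspaces of $\PP^{a,b}(S)$ are then the spaces of harmonic forms $\Hom_{K_\infty}(\sigma_{a,b},\pi)$, for $\pi$ of type $(a,b)$.

\subsection{Weil representations}

We refer to \cite{HKS} and \cite{Ho} for what follows. Fix a nontrivial character of $F\backslash\A$. Let $W$ be a skew-Hermitian space over $E$ of dimension $i$. Let $\chi$ be a Hecke character of $E$ whose restriction to $\A^\times$ is the $i$th power of the quadratic character of $E/F$. Together with a similar character for $V$, which plays no role, these data define a Weil representation $\omega$ of $\G(\A)\times\U(W)(\A)$ on a Schwartz space $\Sch=\Sch_\infty\otimes\Sch_f$. Changing $\chi$ twists $\omega$ by an automorphic character of $\det(g)$, and all such twists arise.

There is a continuous linear form $\Theta$ on $\Sch$, invariant under $\G(F)\times\U(W)(F)$. We put $\theta_\phi(g)=\Theta(\omega(g)\phi)$. If $W=W_1\oplus\dots\oplus W_i$ is an orthogonal sum of lines and $\chi=\chi_1\cdots\chi_i$, then $\Sch$ is the completed tensor product of the spaces attached to the $(W_j,\chi_j)$, and
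\begin{equation}\label{product}
\theta_{\phi_1\otimes\dots\otimes\phi_i}=\theta_{\phi_1}\cdots\theta_{\phi_i}.
\end{equation}
We say that $\pi$ \emph{comes from} $(W,\chi)$ if it is not orthogonal to all the $\theta_\phi$.

An orthogonal decomposition of $W$ into lines determines a dense subspace $\Fo=\bigotimes_{v\mid\infty}\Fo_v$ of $\Sch_\infty$, the Fock space. At $v_0$, up to a twist by a power of $\det$, each line contributes one of the following two modules, according to its sign.
\begin{itemize}
\item A line of one sign, which we call positive, contributes $\C[z_1,\dots,z_n,w]$. The $z_l$ span the standard representation of $\U(n)$, and $\U(n)$ fixes $w$. An element $t\in\U(1)$ acts by $t^{-1-d}$ on polynomials of degree $d$ in $w$. The space $\pp^+$ acts by the operators $z_lw$, and $\pp^-$ by the operators $\partial^2/\partial z_l\partial w$.
\item A negative line contributes the complex conjugate module $\C[z'_1,\dots,z'_n,w']$.
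\end{itemize}
If there are $r$ positive and $s$ negative lines, then $\Fo_{v_0}$ is the tensor product of these modules, twisted by $\det^{-c}$ for an integer $c=c_{v_0}$. In the metaplectic normalization, $\U(n)$ acts on the constants by $\det^{(r-s)/2}$. If $\chi_{v_0}(z)=(z/\bar z)^x$, then $\omega$ is the twist of that normalization by $\det^x$. Thus
\begin{equation}\label{twist}
c=-x-(r-s)/2.
\end{equation}

At a real place $v\ne v_0$, the space $\Fo_v$ is the symmetric algebra on $r_v$ copies of the standard representation of $\U(n+1)$ and $s_v$ copies of its dual, twisted by some $\det^{-c_v}$. Here $r_v+s_v=i$.

We call $\chi$ \emph{normalized} if $c_v=0$ for every real place $v$. Normalized characters exist, because every character of $\U(1)(F\otimes\mathbb{R})$ extends to the compact group $\U(1)(F)\backslash\U(1)(\A)$.

\subsection{The automorphic input}

The following theorem is proved in Part 3 of \cite{BMM}.

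\begin{theorem}[Bergeron--Millson--Moeglin]\label{th-BMM}
Let $\pi$ be of type $(a,b)$, with $3(a+b)+|a-b|<2(n+1)$. Then $\pi$ comes from some $(W,\chi)$ with $\dim W=a+b$.
\end{theorem}

The inequality holds whenever $a+b\le n/2$. For Theorem \ref{thC}(ii) we need the criterion that lies behind this result. It goes back to Kudla--Rallis, Moeglin and Ginzburg--Jiang--Soudry; for unitary groups see \cite[Appendix B]{Liu}. Note that every $\pi$ is cuspidal, as $\G$ is anisotropic.

\begin{theorem}\label{th-pole}
Let $\chi$ be a conjugate self-dual Hecke character of $E$, and let $2\le k\le n$. If the partial standard $L$-function $L^\Sigma(s,\pi\times\chi^{-1})$ has a pole at $s=(k+1)/2$, then $\pi$ comes from $(W,\chi)$ for some $W$ of dimension $n+1-k$.
\end{theorem}

We can now state \emph{condition (A)}. It asks that, for each $\pi$ of type $(a,b)$, there be a formal sum $\psi=\boxplus_j\,\mu_j\boxtimes[k_j]$ with the two properties below. Here $\mu_j$ is a conjugate self-dual unitary cuspidal representation of $\GL_{d_j}$ over $E$, $[k_j]$ is the irreducible representation of $\mathrm{SL}_2(\C)$ of dimension $k_j$, and $\sum d_jk_j=n+1$.
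\begin{itemize}
\item[(i)] The parameter $\psi$ gives the Satake parameters of $\pi$ at almost all places. By strong multiplicity one, it then depends only on $\pi_f$.
\item[(ii)] The representation $\pi_{v_0}$ lies in the Adams--Johnson packet \cite{AJ} of $\psi_{v_0}$.
\end{itemize}
This is part of condition (C) of \cite{MS}.

We use (ii) in the following form. The infinitesimal character $(n/2,n/2-1,\dots,-n/2)$ is cut into strings. The constituent $\mu_j\boxtimes[k_j]$ gives $d_j$ strings of length $k_j$, centered at the exponents of $\mu_j$ at $v_0$. Then (ii) says that one of these strings is obtained by deleting the first $a$ and the last $b$ entries. It corresponds to the factor $\U(n-a-b,1)$ of the Levi subgroup from which $A(a,b)$ is cohomologically induced. Its length is $n+1-a-b$ and its center is $(b-a)/2$.

\section{Proof of Theorem \ref{thC}}

Throughout this section, $\pi$ has type $(a,b)$ with $0<i=a+b<n$, and it comes from a pair $(W,\chi)$ with $\dim W=i$. We write $\sigma=\sigma_{a,b}$ and fix an orthogonal decomposition of $W$ into lines.

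Let $\rho(\phi)$ be the orthogonal projection of $\theta_\phi$ to the closure of $\pi$ in $L^2$. The map $\rho$ is nonzero, continuous and $\G(\A)$-equivariant. Since $\Fo$ is dense and $\pi$ is irreducible, $\rho$ restricts to a surjection
\begin{equation}\label{surj}
\Fo\otimes\Sch_f\longrightarrow\pi .
\end{equation}
In particular, every $K_\infty$-type of $\pi$ occurs in $\Fo$.

Consider a symmetric algebra on $r$ copies of the standard representation of a compact unitary group and $s$ copies of its dual. By Pieri's rule, its highest weights have at most $r$ positive entries and at most $s$ negative ones. At $v\ne v_0$, the trivial representation occurs in $\Fo_v$ and $i<n+1$, so $c_v=0$. At $v_0$ we get:
\begin{equation}\label{weights}
\parbox{0.82\textwidth}{if $\nu$ is the highest weight of a $\U(n)$-type of $\pi$, then $\nu+(c,\dots,c)$ has at most $r$ positive and at most $s$ negative entries.}
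\end{equation}

\begin{lemma}\label{low}
If $i\le n/2$, then $c=0$.
\end{lemma}

\begin{proof}
By \eqref{weights}, the weight $\nu_{a,b}+(c,\dots,c)$ has at least $n-i$ zero entries. If $c\ne0$, it has at most $\max(a,b)\le i\le n-i$ of them. This forces $i=n/2$, and $(a,b,c)=(i,0,-1)$ or $(0,i,1)$. The two cases are conjugate, so we treat the first.

Let $y\in A(i,0)$ be a highest weight vector of $\sigma$. It is killed by $\pp^-$, because harmonic $(i,0)$-forms are holomorphic. Let $(X_+,H,X_-)$ be the $\mathfrak{sl}_2$-triple in which $X_+$ is a highest weight vector of $\pp^+$. Then $Hy=(1+i)y$ and $X_-y=0$, so $X_+y\ne0$. This is a highest weight vector of $\U(n)$-weight $(2,1^{i-1},0^i)$. Adding $c=-1$ gives $i+1$ nonzero entries, which contradicts \eqref{weights}.
\end{proof}

Suppose from now until the end of Proposition \ref{key} that $c=0$. Then $\chi$ is normalized. Applying \eqref{weights} to $\nu_{a,b}$ gives $r\ge a$ and $s\ge b$, hence $(r,s)=(a,b)$. We write $\chi=\chi_1\cdots\chi_i$ with each $\chi_j$ normalized for $W_j$: if the first $i-1$ factors are normalized, so is the last.

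For a positive line $W_j$, let $\varphi_j$ be the linear map from $\pp^+$ to the Fock space of $W_j$ that sends the $l$th basis vector to $z_l$ at $v_0$, tensored with the constant $1$ at the other real places. It is $K_\infty$-equivariant, and its image is killed by $\pp^-$. So, for every finite Schwartz function $\phi_j$, the map
\[\eta_j:\xi\longmapsto\theta_{\varphi_j(\xi)\otimes\phi_j}\]
is a holomorphic one-form on some $S^K$. In particular it is closed. A negative line gives in the same way a map $\varphi_j$ on $\pp^-$, and antiholomorphic one-forms $\eta_j$. Put
\[\Phi=\varphi_1\wedge\dots\wedge\varphi_i:\ \wedge^a\pp^+\otimes\wedge^b\pp^-\longrightarrow\Fo .\]
By \eqref{product}, we have
\begin{equation}\label{wedge}
(\eta_1\wedge\dots\wedge\eta_i)(\xi)=\theta_{\Phi(\xi)\otimes\phi_1\otimes\dots\otimes\phi_i}.
\end{equation}

The next lemma is a case of Howe's theory of harmonics \cite{Ho}. Let $\mathfrak{h}$ be the complexified Lie algebra of $\U(W)(F\otimes\mathbb{R})$.

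\begin{lemma}\label{cyclic}
The $\mathfrak{h}$-module $\Hom_{K_\infty}(\sigma,\Fo)$ is generated by $\Phi|_\sigma$.
\end{lemma}

\begin{proof}
We work one real place at a time. At $v_0$, denote the variables by $z^j,w^j$ for $1\le j\le a$, and by $z'^m,w'^m$ for $1\le m\le b$. Put $q_{jm}=\sum_lz^j_lz'^m_l$.

By the first fundamental theorem of invariant theory, the $\U(n)$-equivariant maps $\wedge^a\pp^+\otimes\wedge^b\pp^-\to\Fo_{v_0}$ are spanned over $\C[q_{jm},w^j,w'^m]$ by maps of the following kind. Some arguments in $\pp^+$ are contracted with arguments in $\pp^-$, and each remaining argument is sent to one of the copies $z^j$ or $z'^m$. A map involving a contraction vanishes on $\sigma$. In the others, antisymmetry forces each copy to be used exactly once, which gives $\pm\Phi$. Equivariance under $\U(1)$ forces the total degrees in the $w^j$ and in the $w'^m$ to agree. Therefore
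\[\Hom_{\U(n)\times\U(1)}(\sigma,\Fo_{v_0})=\C[q_{jm},\,w^jw'^m]\cdot\Phi|_\sigma .\]

Up to nonzero scalars, the noncompact root vectors of $\U(W_{v_0})$ act by $q_{jm}+D_{jm}$ and $w^jw'^m+D'_{jm}$, where $D_{jm}$ and $D'_{jm}$ are second order operators with constant coefficients. These lower the degree, so the claim at $v_0$ follows by induction on the degree.

At $v\neq v_0$, the same theorem shows that the $\U(n+1)$-invariants of $\Fo_v$ are the polynomials in the analogues of the $q_{jm}$. Multiplication by each of these is the action of an element of $\mathfrak{h}$.
\end{proof}

\begin{proposition}\label{key}
If $c=0$, the subspace $\Hom_{K_\infty}(\sigma,\pi)$ of $\HH^i(S)\otimes\C$ is not orthogonal to $\RR^i$ for the Hodge metric.
\end{proposition}

\begin{proof}
Suppose that it is. Its elements are harmonic, so they are then $L^2$-orthogonal to all the closed forms $\eta_1\wedge\dots\wedge\eta_i$. The pure tensors span $\Sch_f$, so by \eqref{wedge},
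\[\rho(\Phi(\xi)\otimes\phi)=0\qquad\text{for all }\xi\in\sigma,\ \phi\in\Sch_f.\]
Let $\gamma\in\U(W)(F)$. As $\gamma$ commutes with $\G(\A)$ and fixes $\Theta$, we have $\rho\circ\omega(\gamma)=\rho$. Hence
\[\rho\bigl(\omega(\gamma_\infty)\Phi(\xi)\otimes\phi\bigr)=\rho\bigl(\Phi(\xi)\otimes\omega(\gamma_f)^{-1}\phi\bigr)=0 .\]
By real approximation and continuity, the left hand side vanishes for every $\gamma_\infty$ in $\U(W)(F\otimes\mathbb{R})$. Differentiating and applying Lemma \ref{cyclic}, we find that $\rho$ kills the whole $\sigma$-isotypic part of $\Fo\otimes\Sch_f$. But $\pi$ contains $\sigma$, and \eqref{surj} is surjective. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
We have $\mathrm{Q}^0=0$, so let $0<i<n$. The representation $\HH^i(S)\otimes\C$ of $\G(\Af)$ is admissible and unitary. So $\mathrm{Q}^i\otimes\C$ is isomorphic to the orthogonal complement of $\RR^i+L\HH^{i-2}(S)$. This complement consists of primitive classes and is the sum of its Hodge components.

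Suppose that $\pi_f$ occurs in it. Then there is a space $\pi$ of some type $(a,b)$, with $a+b=i$ and with finite part $\pi_f$, such that $\Hom_{K_\infty}(\sigma_{a,b},\pi)$ is orthogonal to $\RR^i$. By Proposition \ref{key}, we reach a contradiction if we show that $\pi$ comes from a pair $(W,\chi)$ with $\dim W=i$ and $c=0$.

In case (i), this follows from Theorem \ref{th-BMM} and Lemma \ref{low}.

In case (ii), put $k=n+1-i\ge2$. By condition (A), the string of length $k$ centered at $(b-a)/2$ belongs to a constituent of $\psi$. As $\psi$ is elementary, this constituent is $\chi\boxtimes[k]$ for a character $\chi$ with exponent $x=(b-a)/2$ at $v_0$, and every $k_j$ is at most $k$. Now
\[L^\Sigma(s,\pi\times\chi^{-1})=\prod_j\prod_{t=0}^{k_j-1}L^\Sigma\Bigl(s-\frac{k_j-1}{2}+t,\ \mu_j\otimes\chi^{-1}\Bigr).\]
At $s=(k+1)/2$, every factor is evaluated at a real number that is at least $1$, so no factor vanishes \cite{JS}. One of the factors is the partial zeta function of $E$ at $1$. So there is a pole, and by Theorem \ref{th-pole}, $\pi$ comes from $(W,\chi)$ with $\dim W=i$.

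Let $(r,s)$ be the signature of $W$ at $v_0$, as in section \ref{theta}. By \eqref{twist}, we have $c=a-r=s-b$. If $c>0$, then $\nu_{a,b}+(c,\dots,c)$ has at least $a>r$ positive entries. If $c<0$, it has at least $b>s$ negative entries. Both contradict \eqref{weights}, so $c=0$.
\end{proof}

\section{K\"unneth conjecture and special subvarieties}

One may ask whether the projectors of Theorem \ref{thA}, or the missing ones, could be built from special subvarieties of $S^K\times S^K$ more general than Hecke correspondences. They cannot.

\begin{proposition}
Let $X$ be a connected component of $S^K$ that has a nonzero holomorphic $r$-form, with $0<r<n$. Then $p^r_X$ is not a linear combination of classes of totally geodesic subvarieties of $X\times X$.
\end{proposition}

\begin{proof}
Let $Z$ be the normalization of an irreducible totally geodesic subvariety of dimension $n$, with projections $f,g:Z\to X$. It acts by $g_*f^*$. Consider the space $U=\HH^{r,0}\oplus\HH^{n,n-r}$, whose second summand is $L^{n-r}\HH^{r,0}$.

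If neither projection is surjective, then $Z$ kills $U$. Indeed $f^*$ kills $\HH^{n,n-r}$, and the image of $g_*$ contains no nonzero holomorphic form.

If one projection is surjective, then $Z$ is uniformized by the graph of a totally geodesic holomorphic map $\B\to\B$, in one direction or the other. Such a map is constant or an isometry. In the first case, $Z$ is a fiber of a projection of $X\times X$, and it kills $U$. In the second case, the action of $Z$ commutes with $L$.

So every linear combination of such classes commutes with $L^{n-r}$ on $\HH^{r,0}$, whereas $p^r_X$ does not.
\end{proof}

Under condition (A), what remains of Conjecture \ref{conj} for $S^K$ concerns the non-elementary parameters, in degrees $n/2<i<n$. For $n=3$, the only such parameters are $\mu\boxtimes[2]$ with $\mu$ cuspidal on $\GL_2$. More generally, for $n$ odd, the parameters $\mu\boxtimes[(n+1)/2]$ should contribute holomorphic forms of degree $(n+1)/2$. For general $\mu$, their motives are not expected to be of abelian type. We therefore expect the bound $n/2$ to be optimal in Theorem \ref{thA}(iii) and in Theorem \ref{thC}(i). The standard conjectures for these parameters will need cycles that come neither from special subvarieties nor from abelian varieties, and we do not know how to construct them.

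\end{document}
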